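\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath,cite}

\newcommand{\ip}[2]{\left\langle #1 , #2 \right\rangle}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Oh}{\widetilde O}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cY}{{\mathcal Y}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lspan}{span}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\tr}{trace}
\def\transp{^{\text{\sf T}}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{On the square-root barrier for linear feasibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a new bound on the number of linear systems needed to solve the feasibility problem
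\[
\text{find } x \in L \cap \interior(\R^n_+)
\]
or its alternative. The subspace $L\subseteq\R^n$ is accessed through {\em weighted projections}, that is, weighted least-squares problems with a single right-hand side. Interior-point methods need $O(\sqrt n\log(n/\delta))$ of them, where $\delta$ is the Grassmann distance from $L$ to ill-posedness.

We show that the exponent $1/2$ is not optimal. There is a randomized algorithm that solves the problem for every well-posed $L$ with an expected number $\Oh(n^{0.499}\log(2/\delta))$ of weighted projections. The analogous bound holds for reducing the duality gap of a linear program. The result concerns the number of linear systems only: the weights are general positive definite matrices, and the computations between two systems are not efficient.
\end{abstract}

\section{Introduction}

Let $K=\R^n_+$ and let $L\subseteq\R^n$ be a linear subspace. We study the pair of alternative problems
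\begin{equation}\label{primal}
\text{find } x\in L\cap\interior(K)\qquad\text{or}\qquad\text{find } s\in L^\perp\cap\interior(K).
\end{equation}
Since the work of Renegar~\cite{Rene95}, the effort needed to solve such problems has been measured against a distance to ill-posedness. The Grassmann distance $\delta(L)$, studied by Amelunxen and B\"urgisser~\cite{AmelB12} and by Pe\~na and Roshchina~\cite{PenaR16}, is a version of this distance that depends on $L$ and not on a matrix representing it.

There is an equally data-independent unit of effort. Given a positive definite matrix $W$ and $v\in\R^n$, the {\em weighted projection} of $v$ on $L$ is the solution to
\begin{equation}\label{eq.wp}
\min_{x\in L}\,\ip{x-v}{W(x-v)}.
\end{equation}
If $L=\Image(A)$, this is one linear system with matrix $A\transp WA$. A Newton step of an interior-point method is a weighted projection, and so is the main operation of the projection and rescaling algorithms in~\cite{Chub15,PenaS17}.

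Path-following methods, which go back to Renegar~\cite{Rene88}, solve \eqref{primal} with $O(\sqrt n\log(n/\delta(L)))$ weighted projections. Whether the factor $\sqrt n$ can be lowered is a long-standing question. The barriers of Nesterov and Nemirovskii~\cite{NestN94} and of Lee and Sidford~\cite{LeeS19} replace $n$ by $\dim(L)$; see~\cite{SongZ26} for a recent semidefinite version. This gives nothing when $\dim(L)$ is about $n/2$. Smaller exponents are known at low accuracy~\cite{ChriKMST11} and for special classes such as unit-capacity flows~\cite{Madr13} and M-matrices~\cite{Vlad25}. Fast solvers such as~\cite{CoheLS21} make the iterations cheaper but not fewer, and methods that stay close to the central path can be forced to take nearly $\sqrt n$ steps~\cite{DezaNT08}. To our knowledge, no bound of the form $n^{1/2-c}\log(n/\delta(L))$ with $c>0$ was known for general $L$, whatever the weights and the amount of additional computation.

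Our main result (Theorem~\ref{thm.main}) is a bound of this form with $c=1/1000$. The algorithm is randomized, its output is always correct, and the bound holds for every $L$.

The proof has three ingredients. First, we split one long step along the central path into many proximal steps, all in the same scaling. In most of these steps the unknown displacement is sparse, up to a small vector and a vector supported on a known set. Second, we show that a single batch of fewer than $\sqrt n$ random projections reveals enough about {\em all} of these displacements to reduce the pairing between their primal and dual parts to a form of low rank plus a small remainder (Proposition~\ref{prop.model}). Third, we show that this structure, combined with non-negativity, yields a weight $W$ for which a simple iteration beats the square-root rate (Theorem~\ref{thm.regular}).

The limits of the result should be stated clearly. It bounds the number of linear systems and gives no improvement in running time. Its subroutines are obtained from the minimax theorem, and we have no efficient implementation of them. They use non-diagonal weights, and we do not know whether diagonal weights suffice. We have not tried to optimize $c$.

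We borrow several tools. The logarithmic parametrization of central points and the divergence $D_0$ follow Permenter~\cite{Perm20}. The passage from priors to randomized algorithms is Yao's principle~\cite{Yao77}. The determinant estimate in Lemma~\ref{lemma.key} is the elliptical potential argument of online learning~\cite{AbbaPS11}. The conditioning in Proposition~\ref{prop.model} is in the spirit of correlation rounding~\cite{RaghT12}, and random rounding as a way to reuse randomness is due to Saks and Zhou~\cite{SaksZ99}. Saving oracle calls by learning a model of the matrix is also the theme of~\cite{KarmOS25}, in the setting of matrix games at low accuracy.

The rest of the paper is laid out as follows. Section~\ref{sec.main} states the main result and reduces it to a halving procedure. Section~\ref{sec.posterior} introduces the posterior mean iteration. Section~\ref{sec.regular} accelerates this iteration by means of random projections. Section~\ref{sec.sharing} shows how to share the random projections among many steps and completes the proof.

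\section{Weighted projections and central points}\label{sec.main}

Throughout, $\|\cdot\|$ is the Euclidean norm of a vector or the operator norm of a matrix, and $\|\cdot\|_F,\|\cdot\|_*$ are the Frobenius and nuclear norms. Products and functions of vectors are taken componentwise, and $\one$ is the vector of ones. For a set $S$ of indices, $v_S$ is obtained from a vector (or matrix) $v$ by setting the entries (or rows) outside $S$ to zero, and $\R^S:=\{v_S:v\in\R^n\}$. We let $P$ denote the orthogonal projection on $L$ and put $P^\perp:=I-P$. We write $A\lesssim B$ or $A=\Oh(B)$ if $A\le C(\log n)^CB$ for an absolute constant $C$. Since $n$ projections determine $L$, we assume that $n$ exceeds a suitable absolute constant.

Algorithms access $L$ only by solving \eqref{eq.wp}, and we refer to each such access as a {\em call}. Observe that one call gives the orthogonal projection of a vector on $W^{1/2}L$. One call also gives a weighted projection on any positive diagonal rescaling of $L$.

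Let $\delta(L)$ be the smallest value of $\|P-\tilde P\|$, where $\tilde P$ is the projection on a subspace $\tilde L$ of the same dimension with $\tilde L\cap K\ne\{0\}\ne\tilde L^\perp\cap K$. Thus $\delta(L)=\delta(L^\perp)$. By \cite[Theorem 1 and Propositions 2 and 3]{PenaR16}, if $L\cap\interior(K)\ne\emptyset$ then
\[
\delta(L)=\min_{u\in K,\,\|u\|=1}\ \max_{x\in L,\,\|x\|=1}\ip ux.
\]
The minimax theorem on the standard simplex then gives a point
\begin{equation}\label{eq.deep}
\hat x\in L,\qquad\|\hat x\|\le1,\qquad\hat x\ge\frac{\delta(L)}{\sqrt n}\one.
\end{equation}

\begin{theorem}\label{thm.main}
There are randomized algorithms with the following properties for every subspace $L\subseteq\R^n$.
\begin{description}
\item[(a)] If $\delta(L)>0$, the first algorithm solves \eqref{primal}. The expected number of calls is $\Oh\left(n^{0.499}\log(2/\delta(L))\right)$.
\item[(b)] Given $a,b\in\interior(K)$ with $ab=\one$ and $\epsilon\in(0,1)$, the second algorithm finds positive vectors $x\in a+L$ and $s\in b+L^\perp$ with $\ip xs\le\epsilon\ip ab$. The expected number of calls is $\Oh\left(n^{0.499}\log(2/\epsilon)\right)$.
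\end{description}
\end{theorem}

The proof relies on the following family of systems. For $\kappa\in\R^n_+$ and $z\in\R^n$ put
\[
x(z):=e^z+\kappa z,\qquad s(z):=e^{-z}-\kappa z,\qquad u(z):=x(z)-s(z).
\]
The {\em system $(\kappa,a,b)$} asks for $z$ such that $x(z)\in a+L$ and $s(z)\in b+L^\perp$. For $\kappa=0$ it defines a point on a central path. Define the {\em divergence}
\[
D_\kappa(z,z'):=-\ip{x(z)-x(z')}{s(z)-s(z')}
\]
and the {\em residual}
\[
w(z):=P^\perp(x(z)-a)-P(s(z)-b).
\]
Observe that $D_\kappa(z,z')\ge D_0(z,z')=\sum_i(2\cosh(z_i-z_i')-2)\ge\|z-z'\|^2$. The residual costs one call, and it is the unique $w$ with $x(z)-w\in a+L$ and $s(z)+w\in b+L^\perp$. Subtracting these relations for two points and using the orthogonality of $L$ and $L^\perp$, we get
\begin{equation}\label{eq.residual}
\ip{w(z)-w(z')}{u(z)-u(z')}=\|w(z)-w(z')\|^2+D_\kappa(z,z').
\end{equation}
In particular the system has at most one solution $z^*$, and
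\begin{equation}\label{eq.test}
\|w(z)\|\le\|u(z)-u(z^*)\|,\qquad D_\kappa(z,z^*)\le\|w(z)\|\,\|u(z)-u(z^*)\|.
\end{equation}
A solution exists if $\kappa>0$, and also if $\kappa=0$ and $a,b>0$. Indeed, define convex functions $f_i$ by $f_i'(x_i(z))=-s_i(z)$. They are superlinear in the first case and equal to $-\log$ in the second. In both cases $\sum_if_i(x_i)+\ip bx$ attains its minimum on $a+L$, and the system is the optimality condition.

Theorem~\ref{thm.main} follows from the next proposition, whose proof occupies the remaining sections.

\begin{proposition}\label{prop.halving}
There is a randomized procedure that, given $a,b\in\R^n$ and $R\in[1/100,5n]$, makes $\Oh(n^{0.499})$ calls and has the following property. If the system $(0,a,b)$ has a solution $z^\dagger$ with $D_0(0,z^\dagger)\le R$, then with probability at least $1-1/n$ the output $z$ satisfies $D_0(z,z^\dagger)\le R/2$.
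\end{proposition}

\noindent{\em Proof of Theorem~\ref{thm.main}.}
In part (a) put $a=b=\one$. Let $z(\theta)$ solve the system $(0,\theta a,\theta b)$, so that $z(1)=\log a$. For $\theta'\in\{\theta/2,2\theta\}$ the vectors $e^{z(\theta)}/\theta-e^{z(\theta')}/\theta'\in L$ and $e^{-z(\theta)}/\theta-e^{-z(\theta')}/\theta'\in L^\perp$ are orthogonal. This gives $D_0(z(\theta),z(\theta'))=n/2$.

Assume we have $z$ with $D_0(z,z(\theta))\le1$. Then $\|z-z(\theta)\|_\infty\le1$, and so $D_0(z,z(\theta'))\le e(n/2+2n)-2n\le5n$. {\em Rescaling at $z$} means replacing $L,a,b$ by $e^{-z}L,e^{-z}a,e^zb$. It translates all solutions by $-z$, and $D_0$ is invariant under translations. Hence $O(\log n)$ applications of Proposition~\ref{prop.halving}, each preceded by a rescaling, give with probability at least $1/2$ a new point $z$ with $D:=D_0(z,z(\theta'))\le1/100$.

Rescale at this point and let $w$ be the residual at $0$. The rescaled solution $z^*$ has $\|u(z^*)\|^2\le D(D+4)$. By \eqref{eq.test}, $D\le1/100$ implies $\|w\|\le1/3$, which in turn implies $D\le1/2$. We repeat the attempt until $\|w\|\le1/3$. We thus pass from $\theta$ to $\theta'$ with an expected number $\Oh(n^{0.499})$ of calls, and we obtain
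\[
\tilde x:=e^z(\one-w)\in\theta'a+L,\qquad\tilde s:=e^{-z}(\one+w)\in\theta'b+L^\perp,
\]
with $\tilde x\ge e^{z(\theta')}/5$ and $\tilde s\ge e^{-z(\theta')}/5$.
\begin{description}
\item[(a)] Halve $\theta$ repeatedly. If $L\cap\interior(K)\ne\emptyset$, the point \eqref{eq.deep} satisfies $\ip{\hat x}{e^{-z(\theta)}}=\theta\ip{\hat x}{\one}\le\theta\sqrt n$. Hence $e^{z(\theta)}\ge\frac{\delta(L)}{\theta n}\one$, and $\tilde x-\theta\one\in L$ is positive once $\theta^2<\delta(L)/(5n)$. In the other case $\tilde s-\theta\one\in L^\perp$ is positive for the same $\theta$.
\item[(b)] Double $\theta$ repeatedly, and observe that $\ip{\tilde x/\theta}{\tilde s/\theta}\le n/\theta^2$.\qed
\end{description}

\section{Posterior means}\label{sec.posterior}

We use the following parameters, where $\gamma:=n^{1/1000}$:
\begin{equation}\label{eq.param}
\begin{gathered}
J:=\gamma^{78},\qquad q:=\gamma^{421},\qquad\ell:=\gamma^{487},\qquad h:=\gamma^{503},\qquad\beta:=\gamma^{924},\\
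\sigma^2:=\ell\beta=\gamma^{1411},\qquad\rho^2:=h\beta=\gamma^{1427}.
\end{gathered}
\end{equation}
The procedure of Proposition~\ref{prop.halving} will solve $\Oh(J)$ systems with an average of $\Oh(q)$ calls each. Note that $Jq=n^{0.499}$.

In this section and the next one we fix a system $(\kappa,a,b)$ with $J\one\le\kappa\le2J\one$ and $\|a\|,\|b\|\le n^2$. An {\em instance} is a subspace $L$ for which the solution $z_L$ lies in the box $Z:=[-2\log n,2\log n]^n$. We write $x:=x(z_L)$ and $s:=s(z_L)$. Both have norm at most $n^3$.

\subsection{Discrete procedures}

A weight is {\em admissible} if $n^{-6}I\preceq W\preceq n^6I$. A {\em discrete procedure} is a deterministic procedure that asks for projections of vectors $v$ with $\|v\|\le n^7$ on subspaces $W^{1/2}L$ with $W$ admissible, subject to the following rule. Each pair $(W,v)$ is first replaced by a nearby point of a fixed finite net, and all answers and the output are rounded to a fixed finite grid. By uniform continuity we can choose the net and the grid, depending only on $n$, so that the resulting errors are at most $n^{-1000}$ for all $L$. In Section~\ref{sec.regular} the procedure also receives Gaussian vectors and their projections. These are rounded to a finite grid so large and so fine that the error has $L^4$ norm at most $n^{-1000}$.

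A {\em prior} is a finitely supported probability distribution on instances.

\begin{lemma}\label{lemma.minimax}
Fix a task and a class of instances. Assume that for every prior on this class some discrete procedure with at most $T$ calls succeeds with probability at least $p$. Then some randomized procedure with at most $T$ calls succeeds with probability at least $p$ on every instance of the class.
\end{lemma}
\begin{proof}
There are finitely many discrete procedures with at most $T$ calls. For each instance, the mixtures of them that succeed with probability at least $p$ form a closed subset of a simplex. By von Neumann's minimax theorem any finitely many of these sets have a common point. By compactness all of them do.
\end{proof}

\subsection{The posterior mean iteration}

Fix a prior and an admissible weight $W$. Let $\cF_t$ be the information available after $t$ steps, with $\cF_0$ trivial, and put
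\[
x_t:=\E[x|\cF_t],\quad s_t:=\E[s|\cF_t],\quad p_t:=W^{1/2}(x_t-a),\quad p_t':=W^{-1/2}(s_t-b).
\]
Step $t+1$ of the {\em posterior mean iteration} asks, as a discrete procedure, for the projections of $p_t$ and $p_t'$ on $W^{1/2}L$. Its progress is measured by the {\em uncertainty}
\begin{equation}\label{eq.U}
U_t:=\ip{p_t}{p_t'}=\tfrac12\E[D_\kappa(z_L,z_{\tilde L})|\cF_t],
\end{equation}
where $L,\tilde L$ are independent samples from the posterior. The identity holds because $\ip{x-a}{s-b}=0$ for every instance. In particular, the procedure can output a point $z\in Z$ with $\E[D_\kappa(z,z_L)|\cF_t]\le2U_t$.

Run $T\le n$ steps, and let $X$ and $Y$ be the $n\times T$ matrices with columns $x_t-x_{t-1}$ and $s_t-s_{t-1}$. For $\Delta\ge n^{-200}$ put
\[
\pi_T(\Delta):=\Pr[U_t>\Delta\text{ for }t=1,\dots,T].
\]

\begin{lemma}\label{lemma.key}
Assume $V\in\R^{T\times(T-k)}$ and $V'\in\R^{T\times(T-k')}$ have orthonormal columns, where $V,V',k,k'$ may depend on the entire run. Then
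\[
T\pi_T(\Delta)\lesssim\E[k+k']+\frac1\Delta\E\left[\|W^{1/2}XV\|_F^2+\|W^{-1/2}YV'\|_F^2\right].
\]
\end{lemma}
\begin{proof}
Let $A:=W^{1/2}X/\sqrt\Delta$, with columns $A_t$, and
\[
r_t:=\min_{c\in\R^{t-1}}\Big\|A_t-\sum_{\tau<t}c_\tau A_\tau\Big\|^2+\|c\|^2.
\]
The Gram determinant of the vectors $(A_t,e_t)$ is $\det(I+A\transp A)=\prod_t(1+r_t)$. Completing $V$ to an orthogonal matrix and applying Fischer's inequality, we get
\[
\sum_t\log(1+r_t)\le\|AV\|_F^2+k\log(1+\|A\|^2)\lesssim\|AV\|_F^2+k.
\]
Define $r_t'$ in the same way from $W^{-1/2}Y/\sqrt\Delta$. It now suffices to show that $r_t,r_t'\le1/2$ implies $U_t\le\Delta$.

If $r_t,r_t'\le1/2$, there are linear combinations $v$ of $p_0,\dots,p_{t-1}$ and $v'$ of $p_0',\dots,p_{t-1}'$, with coefficients bounded by $2$, such that $\|p_t-v\|^2\le\Delta/2$ and $\|p_t'-v'\|^2\le\Delta/2$. Let $\Pi$ be the projection on $W^{1/2}L$ for one instance $L$ in the support of the posterior, and let $\approx$ denote equality up to $n^{-900}$. All instances in this support have nearly the same projections of $v$ and $v'$. Each of them has $W^{1/2}(x-a)$ in its own subspace $W^{1/2}L$, and $W^{-1/2}(s-b)$ orthogonal to it. Averaging over the posterior gives
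\[
\langle p_t,\Pi^\perp v\rangle\approx0,\quad\langle p_t,\Pi^\perp v'\rangle\approx0,\quad\ip{p_t'}{\Pi v}\approx0,\quad\ip{p_t'}{\Pi v'}\approx0.
\]
Therefore $U_t\approx\langle p_t-\Pi v,\,p_t'-\Pi^\perp v'\rangle$, and
\[
\|p_t-\Pi v\|^2\approx\|p_t-v\|^2-\|\Pi^\perp v\|^2,\qquad\|p_t'-\Pi^\perp v'\|^2\approx\|p_t'-v'\|^2-\|\Pi v'\|^2.
\]
The Cauchy--Schwarz inequality yields $U_t\le\Delta$.
\end{proof}

For $\lambda>0$ let $\psi_\lambda(y):=y^2$ if $|y|\le\lambda$ and $\psi_\lambda(y):=2\lambda|y|-\lambda^2$ otherwise. For a vector put $\psi_\lambda(v):=\sum_i\psi_\lambda(v_i)$. Observe that $\psi_\lambda$ is convex, $\psi_\lambda(y)\le\min(y^2,2\lambda|y|)$, $\psi_\lambda(v+v')\le2\psi_\lambda(v)+2\psi_\lambda(v')$, and $\psi_\lambda/\lambda$ is non-increasing in $\lambda$. The next lemma is a form of an inequality of Burkholder~\cite{Burk73}.

\begin{lemma}\label{lemma.mart}
Assume $y_t=\E[y|\cF_t]$ is a scalar martingale and put $y^*:=\max_{0\le t\le T}|y_t|$. Then
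\[
\Pr[y^*>\lambda]\le\frac{\E\psi_\lambda(y)}{\lambda^2},\qquad\E\Big[1_{\{y^*\le\lambda\}}\sum_t(y_t-y_{t-1})^2\Big]\le\E\psi_\lambda(y).
\]
\end{lemma}
\begin{proof}
The first bound is Doob's inequality for the submartingale $\psi_\lambda(y_t)$. For the second one, the terms $\psi_\lambda(y_t)-\psi_\lambda(y_{t-1})-\psi_\lambda'(y_{t-1})(y_t-y_{t-1})$ are non-negative, they equal $(y_t-y_{t-1})^2$ when $y^*\le\lambda$, and their sum has mean at most $\E\psi_\lambda(y)$.
\end{proof}

\begin{corollary}\label{corol.plain}
Assume there are fixed vectors $x^\circ,s^\circ$ such that
\[
\psi_\lambda(W^{1/2}(x-x^\circ))+\psi_\lambda(W^{-1/2}(s-s^\circ))\le\Psi
\]
on the support of the prior. Then $T\pi_T(\Delta)\lesssim\Psi/\lambda^2+\Psi/\Delta$.
\end{corollary}
\begin{proof}
Let the columns of $V$ span the common kernel of those rows of $W^{1/2}X$ for which the corresponding entry of $W^{1/2}(x_t-x^\circ)$ exceeds $\lambda$ in absolute value at some time. Define $V'$ likewise and apply Lemmas~\ref{lemma.key} and~\ref{lemma.mart}.
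\end{proof}

\subsection{Polishing}

Corollary~\ref{corol.plain} already gives the usual square-root rate. We will use it to turn rough solutions into accurate ones.

\begin{proposition}\label{prop.polish}
Assume $z^\circ\in Z$ and $1\le\Delta\le n^{3/2}$. There is a randomized procedure with $\Oh(1+\sqrt\Delta/J)$ calls that, for every instance with $D_\kappa(z^\circ,z_L)\le\Delta$, returns with probability at least $0.9$ a point $z\in Z$ with $D_\kappa(z,z_L)\le n^{-100}$.
\end{proposition}
\begin{proof}
It suffices to show that for $n^{-100}\le\Delta\le n^{3/2}$ the bound $\Delta$ can be halved with $\Oh(1+\sqrt\Delta/J)$ calls and failure probability $O(1/\log^2n)$. By Lemma~\ref{lemma.minimax} we may fix a prior.

Let $\mu:=e^{z^\circ}+\kappa$ and $\nu:=e^{-z^\circ}+\kappa$, let $W$ be diagonal with entries $\nu_i/\mu_i$, and put $v:=W^{1/2}(x-x(z^\circ))$. The derivatives of $x_i(\cdot)$ and $-s_i(\cdot)$ equal $\mu_i\ge J$ and $\nu_i\ge J$ at $z^\circ$, and their logarithms are $1$-Lipschitz. Hence the $i$th term of $D_\kappa(z^\circ,z_L)$ is at least $v_i^2/e^2$ if $|z^\circ_i-z_{L,i}|\le1$. Otherwise $|s_i-s_i(z^\circ)|\ge\nu_i/e$, and the term is at least $J|v_i|/e$. Thus $\psi_J(v)=O(\Delta)$, and the same holds on the dual side.

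Apply Corollary~\ref{corol.plain} with $\lambda=\max(J,\sqrt\Delta)$ and $\Psi=O(\lambda\Delta/J)$. With probability at least $1-1/\log^2n$ the uncertainty drops to $\Delta/\log^2n$ within $\Oh(1+\sqrt\Delta/J)$ steps. Now use \eqref{eq.U} and Markov's inequality.
\end{proof}

\section{Regular instances}\label{sec.regular}

In addition to $(\kappa,a,b)$ we now fix a point $z^\circ\in Z$, index sets $H\subseteq S$ with $|S|=m:=\lceil n\log^3n/\ell\rceil$, and vectors $c_i\in\R^n$ for $i\in H$. We assume that $|x_i(z^\circ)|,|s_i(z^\circ)|\le2\ell$ for $i\notin S$. Put $dx:=x-x(z^\circ)$ and $ds:=s-s(z^\circ)$. An instance is {\em regular} if the following conditions hold:
\begin{description}
\item[(R1)] $Pe_i=c_i$ for all $i\in H$.
\item[(R2)] $\|e^{z_L}\|_1+\|e^{-z_L}\|_1\le n\log^2n$.
\item[(R3)] $\|P^\perp dx\|\le\sigma$ and $\|P\,ds\|\le\sigma$.
\item[(R4)] $\psi_\ell(v_{S^c})\le40\sigma^2$ and $\psi_h(v_{H^c})\le40\rho^2$ for $v\in\{dx,ds\}$.
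\end{description}
Put $M:=\lceil\gamma^{499}\rceil$ and $\alpha:=\sqrt{M/m}$, so that $1/\alpha\lesssim\gamma^7$. A {\em sketch} consists of $M$ independent quadruples $(g,g',Pg,Pg')$, where $g\sim N(0,I)$ and $g'\sim N(0,I+\alpha I_S)$ are independent.

\begin{theorem}\label{thm.regular}
There is a randomized procedure that receives a sketch, makes $\Oh(q)$ calls, and for every regular instance returns with probability at least $0.9$ a point $z\in Z$ with $D_\kappa(z,z_L)\le J^2q^2$.
\end{theorem}

The proof relies on Proposition~\ref{prop.model} and Proposition~\ref{prop.weight} below. The first extracts a model of $P$ from the sketch, and the second turns the model into a weight.

\subsection{A low-rank model}

\begin{proposition}\label{prop.model}
For every prior on regular instances there are a symmetric matrix $\bar P$ and a subspace $\cE\supseteq\R^S$, both functions of the rounded sketch, such that
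\begin{equation}\label{eq.model}
\dim(\cE)\lesssim\gamma^{545},\qquad\E\left[\dist((I-\bar P)dx,\cE)^2+\dist(\bar P\,ds,\cE)^2\right]\lesssim\sigma^2.
\end{equation}
\end{proposition}
\begin{proof}
Let $Q$ be the projection on the orthogonal complement of $\lspan\{e_i,c_i:i\in H\}$. By (R1), $Q$ commutes with $P$ for every regular instance.

Let $y$ be obtained from $dx$ by keeping only the entries with $i\notin S$ and $|dx_i|>\ell$, or with $i\in S\setminus H$ and $|dx_i|>h$, and rounding them to integers. By (R4), $y$ has at most $80\beta/\ell$ non-zero entries, so it belongs to a fixed finite set $\cY$ with $\log|\cY|\lesssim\beta/\ell$. Furthermore,
\begin{equation}\label{eq.split}
dx=y+dx_H+v_1+v_0,\qquad v_1\in\R^S,\quad\|v_1\|=O(\rho),\quad\|v_0\|=O(\sigma).
\end{equation}
Since $QP^\perp dx_H=0$, condition (R3) gives $\|QP^\perp y\|=O(\rho)$. Define $y'\in\cY$ from $ds$ in the same way.

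Let $O_1,\dots,O_M$ be the rounded quadruples. By the chain rule for mutual information, there is $r$ with $M/2\le r<M$ such that the information between $(y,y')$ and $O_{r+1}$, conditional on $\cF:=(O_1,\dots,O_r)$, is $\Oh(\beta/(\ell M))=\Oh(\gamma^{-62})$. Put $\bar P:=\E[P|\cF]$. Let $\tilde L$, with projection $\tilde P$, be an independent copy of $L$ conditional on $\cF$.

Consider a function $f$ of $(\cF,y,O_{r+1})$. Let $\tilde f$ be its value when $O_{r+1}$ is generated from $\tilde L$ while $y$ still comes from $L$. The Kullback--Leibler divergence between the two laws is at most the above mutual information, and it dominates the squared Hellinger distance. Hence the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq.transfer}
|\E f-\E\tilde f|\lesssim\gamma^{-31}\left(\E f^2+\E\tilde f^2\right)^{1/2}.
\end{equation}

We next bound $QP^\perp y$ with $\tilde P$ in place of $P$. For $v\in\cY$ let $\hat N(v)$ be the root mean square of $\langle P^\perp g,Qv\rangle$ over the first $r$ quadruples, computed from the rounded data. Since $r$ is much larger than $\log|\cY|$, chi-square tail bounds show that with probability at least $1-n^{-100}$
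\[
\left|\hat N(v)-\|QP^\perp v\|\right|\le\tfrac12\|QP^\perp v\|+1\quad\text{for all }v\in\cY.
\]
The same is true with $\tilde P$, because $(\cF,\tilde L)$ and $(\cF,L)$ have the same law. Hence $\|Q\tilde P^\perp y\|=O(\rho)$ with probability at least $1-2n^{-100}$. As $\|y\|=O(n^3)$, the vector
\[
\zeta:=Q(I-\bar P)y=\E[Q\tilde P^\perp y\,|\,\cF,L]
\]
has norm $O(\rho)$ with probability at least $1-n^{-90}$.

Let $N:=\lceil m\gamma^{32}\rceil$. Let $\cE_1\subseteq\Image(Q)$ be spanned by $N$ leading eigenvectors of $\E[\zeta\zeta\transp|\cF]$, and let $\xi$ be the component of $\zeta$ orthogonal to $\cE_1$. Then $\xi=Q\xi$ is a function of $(\cF,y)$, and
\begin{equation}\label{eq.cov}
\E[\xi\xi\transp|\cF]\preceq\frac{\E[\|\zeta\|^2|\cF]}{N}I.
\end{equation}
We claim that $\eta:=(\E\|\xi\|^2)^{1/2}\lesssim\sigma$. We may assume $\eta\ge\sigma$, and then $\E\|\xi\|^4\lesssim\rho^2\eta^2$. We apply \eqref{eq.transfer} twice. The rounding of $O_{r+1}$ changes the moments involved by less than $n^{-900}$ and is ignored.

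First take $f=\langle P^\perp g',\xi\rangle^2-\langle P^\perp g,\xi\rangle^2$. Then $\E f=\alpha\E\|(P^\perp\xi)_S\|^2$. Since $\tilde P$ and $\xi$ are conditionally independent, \eqref{eq.cov} gives $\E\tilde f=\alpha\E\|(\tilde P^\perp\xi)_S\|^2\lesssim\alpha m\rho^2/N$. Both second moments are $O(\E\|\xi\|^4)$. Thus
\begin{equation}\label{eq.flag}
\E\|(P^\perp\xi)_S\|^2\lesssim\rho^2\gamma^{-32}+\rho\eta\gamma^{-24}.
\end{equation}
Next take $f=\ip g\xi\langle P^\perp g,Qy\rangle$. Then $\E f=\E\langle\xi,P^\perp y\rangle$ and $\E\tilde f=\E\ip\xi\zeta=\eta^2$. Both second moments are $O(\rho^4)$. By \eqref{eq.split},
\[
\langle\xi,P^\perp y\rangle=\langle\xi,P^\perp dx-P^\perp v_0\rangle-\langle(P^\perp\xi)_S,v_1\rangle.
\]
Combining \eqref{eq.transfer}, (R3), \eqref{eq.flag} and $\sigma=\rho\gamma^{-8}$, we get
\[
\eta^2\lesssim\rho^2\gamma^{-31}+\sigma\eta+\rho\left(\rho^2\gamma^{-32}+\rho\eta\gamma^{-24}\right)^{1/2}\lesssim\sigma^2+\sigma\eta+\sigma^{3/2}\eta^{1/2},
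\]
which proves the claim.

Define $\cE_2$ in the same way from $y'$, exchanging the roles of $P$ and $P^\perp$, and put $\cE:=\R^S+\bar P\R^S+\cE_1+\cE_2$. Then $\dim(\cE)\le2m+2N\lesssim\gamma^{545}$. Since $c_i=\bar Pe_i$ for $i\in H$, we have $\Image(I-Q)\subseteq\cE$. Hence \eqref{eq.split} gives $\dist((I-\bar P)dx,\cE)\le\|\xi\|+\|v_0\|$, and likewise for $ds$.
\end{proof}

\subsection{Choice of the weight}

Put $\Lambda:=n/q=\gamma^{579}$.

\begin{proposition}\label{prop.weight}
Assume a prior on regular instances has uncertainty $U_0\le\Lambda^2$ and satisfies \eqref{eq.model} for a fixed symmetric matrix $\bar P$ and a fixed subspace $\cE\supseteq\R^S$. Then for every $T\le n$ there is an admissible weight for which $T\pi_T(\Delta)\lesssim q+\sigma\rho/\Delta$.
\end{proposition}
\begin{proof}
By \eqref{eq.U} and $D_0\le D_\kappa$ we have $\ip{\E e^{z_L}}{\E e^{-z_L}}\le n+U_0$. Together with (R2) and $\|\kappa z_L\|_\infty\lesssim J$ this gives
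\begin{equation}\label{eq.overlap}
\sum_i\E|x_i|\,\E|s_i|\lesssim U_0+J^2n\lesssim\Lambda^2.
\end{equation}

Consider a run of $T$ steps with an arbitrary admissible weight. Call an index $i\in S$ {\em wild} if $\max_t|x_{t,i}|>\Lambda$. Call an index $i\notin S$ {\em wild} if $\max_t|x_{t,i}-x_i(z^\circ)|>h$, {\em flat} if this maximum is at most $3\ell$, and {\em sharp} otherwise. Let $\hat X$ be obtained from $X_{S^c}$ by setting the wild rows to zero. By Lemma~\ref{lemma.mart}, (R2) and (R4), the expected number of wild indices is $\Oh(n/\Lambda+\rho^2/h^2)=\Oh(q)$, and $\E\|\hat X\|_F^2=O(\rho^2)$.

Let the columns of $V$ be an orthonormal basis of the vectors in $\R^T$ that are orthogonal to the wild rows of $X$ and to the right singular vectors of $\hat X$ with singular value above $\rho/\sqrt q$. The codimension $k$ satisfies $\E k\lesssim q$. Write $F:=XV=F_S+F^\flat+F^\sharp$, where the last two terms contain the flat and the sharp rows. Let $\Pi$ be the projection on $\cE^\perp$. The random matrix $F$ has the following properties.
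\begin{description}
\item[(i)] For $i\in S$, the $i$th row of $F$ has expected squared norm at most $2\Lambda\E|x_i|$.
\item[(ii)] $\E\|F_{S^c}\|_F^2\lesssim\rho^2$ and $\E\|F^\flat\|_F^2\lesssim\sigma^2$.
\item[(iii)] $\|F^\sharp\|^2\le\rho^2/q$, and the $i$th row of $F^\sharp$ is non-zero with probability at most $2\E|x_i|/\ell$.
\item[(iv)] $\E\|\Pi(I-\bar P)F\|_F^2\lesssim\sigma^2$.
\end{description}
Properties (i)--(iii) follow from the choice of $V$, Lemma~\ref{lemma.mart} and (R4). For (iii) note that a sharp index has $\max_t|x_{t,i}|>\ell$. Property (iv) follows from \eqref{eq.model} and the orthogonality of martingale differences. Construct $V'$ and $G:=YV'$ in the same way on the dual side, with $\bar P$ in place of $I-\bar P$.

Each admissible weight thus gives a pair $(\E FF\transp,\E GG\transp)$. Let $\mathcal C$ be the convex hull of all these pairs. We claim that for $(C,C')\in\mathcal C$
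\begin{equation}\label{eq.fidelity}
\min_{W\text{ admissible}}\tr(WC)+\tr(W^{-1}C')\lesssim\sigma\rho.
\end{equation}
The objective is convex in $W$ and linear in $(C,C')$. By the minimax theorem, the claim gives one weight that satisfies the bound on all of $\mathcal C$, and in particular for the pair that it generates itself. Lemma~\ref{lemma.key} then finishes the proof.

To prove the claim, observe that (i)--(iv) are preserved under mixtures. Hence $(C,C')$ comes from finitely many outcomes $(F_\omega,G_\omega)$, with probabilities $p_\omega$, that satisfy them. Let $\mathbf F$ and $\mathbf G$ be the block rows with blocks $\sqrt{p_\omega}F_\omega$ and $\sqrt{p_\omega}G_\omega$, so that $C=\mathbf F\mathbf F\transp$ and $C'=\mathbf G\mathbf G\transp$. We decompose $\mathbf F\transp\mathbf G$ in two ways.

On the one hand,
\[
\mathbf F\transp\mathbf G=\mathbf R+(\Pi(I-\bar P)\mathbf F)\transp\mathbf G+\mathbf F\transp\Pi\bar P\mathbf G,
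\]
where $\mathbf R$ has rank at most $2\dim(\cE)$. Since $\Pi$ vanishes on $\R^S$, (ii) and (iv) give $\|\mathbf F\transp\mathbf G-\mathbf R\|_*\lesssim\sigma\rho$.

On the other hand, let $\mathbf S:=(\mathbf F^\sharp)\transp\mathbf G^\sharp$. Bounding the contribution of each row in $S$ separately, we get from (i), (ii) and \eqref{eq.overlap}
\[
\|\mathbf F\transp\mathbf G-\mathbf S\|_*\lesssim\sigma\rho+\Lambda\sum_{i\in S}\sqrt{\E|x_i|\,\E|s_i|}\lesssim\sigma\rho+\Lambda^2\sqrt m.
\]
The matrix $(F_\omega^\sharp)\transp G_{\omega'}^\sharp$ has norm at most $\rho^2/q$, and its rank is at most the number of rows that are non-zero in both factors. Summing over all pairs $(\omega,\omega')$ and using (iii) and \eqref{eq.overlap}, we get
\[
\|\mathbf S\|_F^2\le\frac{\rho^4}{q^2}\sum_i\frac{4\,\E|x_i|\,\E|s_i|}{\ell^2}\lesssim\frac{\rho^4\Lambda^2}{q^2\ell^2}.
\]

Now $\|\mathbf R\|_*=\tr(\mathbf O\transp\mathbf R)$ for a partial isometry $\mathbf O$ of the same rank as $\mathbf R$. Hence $\|\mathbf R\|_*\le\sqrt{2\dim(\cE)}\,\|\mathbf S\|_F+\|\mathbf R-\mathbf S\|_*$, and so
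\[
\|\mathbf F\transp\mathbf G\|_*\lesssim\sigma\rho+\Lambda^2\sqrt m+\gamma^{272.5}\,\frac{\rho^2\Lambda}{q\ell}\lesssim\gamma^{1419}+\gamma^{1414.5}+\gamma^{1370.5}\lesssim\sigma\rho.
\]
By (R2), $\tr(C),\tr(C')\le n^3$. Thus appending the block $n^{-2}I$ to both $\mathbf F$ and $\mathbf G$ changes this nuclear norm by $O(1)$. It replaces $C,C'$ by $\hat C:=C+n^{-4}I$ and $\hat C':=C'+n^{-4}I$. The weight
\[
W:=\hat C^{-1/2}(\hat C^{1/2}\hat C'\hat C^{1/2})^{1/2}\hat C^{-1/2}
\]
satisfies $W\hat CW=\hat C'$ and is therefore admissible. Finally,
\[
\tr(W\hat C)=\tr(W^{-1}\hat C')=\|\hat C^{1/2}\hat C'^{1/2}\|_*=\|\mathbf F\transp\mathbf G\|_*+O(1),
\]
where the last step follows from polar decomposition. This proves \eqref{eq.fidelity}.
\end{proof}

\noindent{\em Proof of Theorem~\ref{thm.regular}.}
By Lemma~\ref{lemma.minimax} we may fix a prior. Compute $\bar P$ and $\cE$ as in Proposition~\ref{prop.model}. Starting from the posterior given the rounded sketch, run the posterior mean iteration with $W=I$. By (R2), $\psi_\Lambda(x)+\psi_\Lambda(s)\lesssim\Lambda n$. Hence by Corollary~\ref{corol.plain} the uncertainty drops to $\Lambda^2$ within $\Oh(n/\Lambda)=\Oh(q)$ steps, with probability at least $0.98$. By Markov's inequality, with probability at least $0.98$ the posterior at the end of this stage still satisfies \eqref{eq.model}, with a larger constant.

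Apply Proposition~\ref{prop.weight} to this posterior with $\Delta=J^2q^2/400$. Since $\sigma\rho/(J^2q^2)=\gamma^{1419-998}=q$, the uncertainty drops to $\Delta$ within $\Oh(q)$ further steps, with probability at least $0.98$. By \eqref{eq.U} and Markov's inequality, the output then satisfies the required bound with conditional probability at least $0.99$.\qed

\section{Sharing the random projections}\label{sec.sharing}

A sketch costs about $Jq$ calls, so Theorem~\ref{thm.regular} is useful only if one sketch serves about $J$ systems. There are two obstacles. The law of the sketch depends on $S$, which is not known in advance. Furthermore, each system must be independent of the sketch that was used to solve its predecessors.

\subsection{Resampling}

The next lemma removes the first obstacle, since $P(\Gamma C)=(P\Gamma)C$.

\begin{lemma}\label{lemma.resample}
Assume $\Gamma\in\R^{n\times100M}$ is standard Gaussian and $S$ is a fixed set of size $m$. There is a random matrix $C\in\R^{100M\times M}$, depending only on $S$, $\Gamma$ and independent randomness, such that $\Gamma C$ is within total variation distance $o(1)$ of a matrix with independent $N(0,I+\alpha I_S)$ columns.
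\end{lemma}
\begin{proof}
Let $\Gamma_1\in\R^{m\times100M}$ consist of the rows in $S$ and put $A:=\Gamma_1\transp\Gamma_1$. Note that $M\to\infty$ and $M/m\to0$. By the theorem of Bai and Yin~\cite{BaiY88}, the empirical spectral distribution of $(A-mI)/(20\sqrt{mM})$ converges to the semicircle law on $[-1,1]$. Hence with probability $1-o(1)$ the matrix $A$ has at least $M$ eigenvalues above, and at least $M$ eigenvalues below, the interval with endpoints $m\pm10\sqrt{mM}$.

Let $\Gamma_2\in\R^{m\times M}$ have independent $N(0,1+\alpha)$ entries, independent of $\Gamma$, and put $A':=\Gamma_2\transp\Gamma_2$. With probability $1-o(1)$ the singular values of $\Gamma_2/\sqrt{1+\alpha}$ lie between $\sqrt m\pm2\sqrt M$~\cite[Theorem II.13]{DaviS01}, and then all eigenvalues of $A'$ lie in the above interval.

On these events, match each eigenvalue of $A'$ with its own pair of eigenvectors of $A$, one from above and one from below. Some unit combination $c$ of the pair has $c\transp Ac$ equal to that eigenvalue. Rotating by the eigenvectors of $A'$, we obtain a matrix $C$, depending only on $(A,A')$, with $C\transp C=I$ and $C\transp AC=A'$. Conditional on $(A,A')$, the matrix $\Gamma_1C$ has Gram matrix $A'$ and its law is invariant under left multiplication by orthogonal matrices. This is also the conditional law of $\Gamma_2$. The rows of $\Gamma C$ outside $S$ are standard Gaussian and independent of $\Gamma_1C$, because $C\transp C=I$.
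\end{proof}

\subsection{A reference sequence}

Assume the hypotheses of Proposition~\ref{prop.halving}. From now on $w$ and $u$ refer to the system $(0,a,b)$. We have $\|e^{z^\dagger}\|_1+\|e^{-z^\dagger}\|_1\le7n$. After replacing $a,b$ by $P^\perp a,Pb$, we may therefore assume $\|a\|,\|b\|\le7n$.

To remove the second obstacle we define a sequence of proximal steps that makes no reference to a sketch. Put $z_0:=0$ and $H_0:=\emptyset$. For $j=1,\dots,J':=\lceil J\log^2n\rceil$ proceed as follows.
\begin{itemize}
\item Let $\kappa_j$ have entries $J$ on $H_{j-1}$ and $2J$ elsewhere.
\item Let $z_j^*$ solve {\em system $j$}, namely $(\kappa_j,\,a+\kappa_jz_{j-1},\,b-\kappa_jz_{j-1})$. Equivalently,
\begin{equation}\label{eq.prox}
w(z_j^*)=-\kappa_j(z_j^*-z_{j-1}).
\end{equation}
\item Draw a shift $\omega_j$ uniformly from the multiples of $n^{-10}$ in $[0,1)$, and obtain $z_j$ by rounding the entries of $z_j^*$ down to $n^{-10}(\mathbb Z+\omega_j)$.
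\item Put $H_j:=H_{j-1}\cup\{i:e^{|z_{j,i}|}>h\}$.
\end{itemize}
Halving the proximal coefficient on $H_j$ is what keeps this set small. Define a metric $d$ by
\[
d(z,z')^2:=\|e^{z/2}-e^{z'/2}\|^2+\|e^{-z/2}-e^{-z'/2}\|^2.
\]

\begin{lemma}\label{lemma.prox}
The following statements hold for all values of the shifts.
\begin{description}
\item[(a)] Every $z\in\{z_j,z_j^*\}$ satisfies $\|e^z\|_1+\|e^{-z}\|_1=O(n\log n)$, and so lies in $Z$. Furthermore $|H_{J'}|=O(n\log n/h)$.
\item[(b)] The average $\bar z$ of $z_1,\dots,z_{J'}$ satisfies $D_0(\bar z,z^\dagger)\le R/2$.
\item[(c)] $\sum_jd(z_j^*,z_{j-1})^2\lesssim n$, $\ \sum_j\|w(z_j)\|^2\lesssim Jn$, and $\sum_jD_{\kappa_j}(z_{j-1},z_j^*)\lesssim Jn$.
\end{description}
\end{lemma}
\begin{proof}
For real $t,t'$ we have the elementary inequalities
\begin{multline}\label{eq.hellinger}
(e^{t/2}-e^{t'/2})^2\le(t-t')e^t-e^t+e^{t'}\le(t-t')(e^t-e^{t'})\\
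\le(4+|t-t'|)(e^{t/2}-e^{t'/2})^2.
\end{multline}
Let $B(z,z'):=(z-z')u(z)-2\cosh z+2\cosh z'\in\R^n$. Its $i$th entry is the sum of the second expression in \eqref{eq.hellinger} at $(z_i,z_i')$ and at $(-z_i,-z_i')$, so it dominates the $i$th term of $d(z,z')^2$. The three-point identity~\cite{ChenT93} reads
\[
B(z^\dagger,z_{j-1})-B(z^\dagger,z_j^*)-B(z_j^*,z_{j-1})=(z_j^*-z_{j-1})(u(z^\dagger)-u(z_j^*)).
\]
By \eqref{eq.prox} and \eqref{eq.residual}, its inner product with $\kappa_j$ is $\|w(z_j^*)\|^2+D_0(z_j^*,z^\dagger)$. Put $\Phi_j:=\langle\kappa_{j+1},B(z^\dagger,z_j)\rangle$. As long as the points lie in $Z$, exchanging $z_j^*$ and $z_j$ changes each quantity in this proof by less than $n^{-3}$. Hence
\begin{multline}\label{eq.descent}
\Phi_{j-1}-\Phi_j+n^{-3}\ge J\,d(z_j^*,z_{j-1})^2+\|w(z_j^*)\|^2+D_0(z_j^*,z^\dagger)\\
+J\sum_{i\in H_j\setminus H_{j-1}}B_i(z^\dagger,z_j).
\end{multline}
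Since $2t\sinh t\le(2+|t|)(2\cosh t-2)$, we have $\Phi_0\le2J\langle z^\dagger,u(z^\dagger)\rangle=O(JR\log n)$.
\begin{description}
\item[(a)] By induction, $J\,d(z^\dagger,z_j^*)^2\le\Phi_{j-1}\le\Phi_0+1$. This gives the first assertion and justifies \eqref{eq.descent}. At most $28n/h$ indices have $e^{|z_i^\dagger|}>h/4$. Any other index has $B_i(z^\dagger,z_j)\ge h/4$ when it enters $H_j$. Summing \eqref{eq.descent} gives the bound on $|H_{J'}|$.
\item[(b)] Sum \eqref{eq.descent} and use the convexity of $D_0(\cdot,z^\dagger)$.
\item[(c)] The first two bounds follow by summing \eqref{eq.descent}. For the third one put $v_j:=z_j-z_{j-1}$ and $u_j:=u(z_j)$. Then
\[
D_{\kappa_j}(z_{j-1},z_j)=D_0(z_{j-1},z_j)+\ip{\kappa_jv_j}{u_j-u_{j-1}}+\|\kappa_jv_j\|^2.
\]
The last two terms add up to $\Oh(Jn)$ by \eqref{eq.hellinger}, \eqref{eq.prox} and the first two bounds. The first term is $\Oh(n)$ for $j=1$ by part (a). For $j\ge2$, \eqref{eq.residual} and \eqref{eq.prox} bound it by $\ip{\kappa_{j-1}v_{j-1}}{u_j-u_{j-1}}+1$. A coordinate contributes positively to this inner product only if it moves in the same direction in steps $j-1$ and $j$. The inner product is therefore at most
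\[
2J\ip{z_j-z_{j-2}}{u_j-u_{j-2}}\lesssim J\left(d(z_j,z_{j-1})^2+d(z_{j-1},z_{j-2})^2\right),
\]
and these terms also add up to $\Oh(Jn)$.\qedhere
\end{description}
\end{proof}

Let $S_j$ be a set of size $m$, chosen by a fixed rule, that contains $H_{j-1}$ and all $i$ with $e^{|z_{j-1,i}|}>\ell$. Such a set exists by Lemma~\ref{lemma.prox}(a). Call step $j$ {\em good} if $j\ge2$ and $d(z_j^*,z_{j-1})^2\le\beta$.

\begin{lemma}\label{lemma.good}
If step $j$ is good, then $L$ is a regular instance for system $j$ with $z^\circ=z_{j-1}$, $H=H_{j-1}$, $S=S_j$ and $c_i=Pe_i$.
\end{lemma}
\begin{proof}
The assumption on $z^\circ$ holds because $\|\kappa_jz_{j-1}\|_\infty\le\ell$. Condition (R1) is clear, and (R2) follows from Lemma~\ref{lemma.prox}(a). We have $dx\in a-e^{z_{j-1}}+L$ and $ds\in b-e^{-z_{j-1}}+L^\perp$. Hence $\|P^\perp dx\|^2+\|P\,ds\|^2=\|w(z_{j-1})\|^2\lesssim Jn$, which gives (R3).

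For (R4), observe that $e^{t'}\le\lambda$ implies $\psi_\lambda(e^t-e^{t'})\le9\lambda(e^{t/2}-e^{t'/2})^2$. To see this, treat the cases $e^t\le4\lambda$ and $e^t>4\lambda$ separately. Apply this bound with $\lambda=\ell$ outside $S_j$ and with $\lambda=h$ outside $H_{j-1}$. The remaining part $\pm\kappa_j(z_j^*-z_{j-1})$ of $dx$ and $ds$ has squared norm $\Oh(Jn)$, which is less than $\sigma^2$.
\end{proof}

\noindent{\em Proof of Proposition~\ref{prop.halving}.}
The procedure tries to compute the reference sequence exactly, and returns $\bar z$. It first draws the shifts and $\lceil10\log n\rceil$ independent {\em batches}. A batch consists of two standard Gaussian matrices, with $M$ and $100M$ columns, together with their projections on $L$. Step $j$ then goes as follows.
\begin{itemize}
\item Obtain $Pe_i$ for those $i\in H_{j-1}$ for which it is not yet known.
\item For each batch, form a sketch for $S_j$ by Lemma~\ref{lemma.resample}. Apply Theorem~\ref{thm.regular} to system $j$, and then apply Proposition~\ref{prop.polish} to its output with $\Delta=J^2q^2$. {\em Accept} the result if its residual in system $j$ has norm at most $n^{-40}$.
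\item If nothing was accepted, apply Proposition~\ref{prop.polish} from $z_{j-1}$ with $\Delta=1,2,4,\dots$, making $\lceil10\log n\rceil$ attempts for each value, until a result is accepted.
\item Round the accepted point with the shift $\omega_j$.
\end{itemize}
By \eqref{eq.test}, a point $z\in Z$ with $D_{\kappa_j}(z,z_j^*)\le n^{-100}$ is accepted, and an accepted point has $\|z-z_j^*\|\le n^{-18}$. The shift $\omega_j$ is independent of $z_j^*$. Hence with probability at least $1-n^{-5}$, for every $j$ all points that close to $z_j^*$ are rounded to $z_j$.

Fix shifts with this property. The reference sequence is now deterministic, and in particular independent of the batches. Consider for each $j$ the execution of step $j$ on the reference data. If the step is good, then by Lemmas~\ref{lemma.resample} and~\ref{lemma.good} each batch independently leads to an accepted point with probability at least $0.8-o(1)$. In any case, each attempt with $\Delta\ge D_{\kappa_j}(z_{j-1},z_j^*)$ does so with probability at least $0.9$. Thus, with probability at least $1-n^{-10}$, this execution returns $z_j$ and makes $\Oh(q)$ calls, plus $\Oh(\sqrt{D_{\kappa_j}(z_{j-1},z_j^*)}/J)$ calls if the step is not good. By a union bound, with probability at least $1-n^{-9}$ this holds for all $j$. In that event the actual run coincides with these executions, by induction on $j$. Lemma~\ref{lemma.prox}(b) then shows that the output is as required.

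It remains to count the calls. The batches cost $\Oh(\gamma^{499})$, the vectors $Pe_i$ cost $\Oh(n/h)=\Oh(\gamma^{497})$, and the terms $\Oh(q)$ add up to $\Oh(Jq)=\Oh(\gamma^{499})$. By Lemma~\ref{lemma.prox}(c) only $\Oh(n/\beta)$ steps are not good. By the same lemma and the Cauchy--Schwarz inequality, their additional cost is
\[
\Oh\left(\frac1J\sqrt{\frac n\beta\cdot Jn}\right)=\Oh(\gamma^{499}).
\]
The total is $\Oh(n^{0.499})$. The procedure stops and returns $0$ if it is about to exceed this bound or meets data outside the stated ranges.\qed

\end{document}
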